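# The Plancherel theorem for geometrically finite groups in real rank one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bunke and Olbrich decomposed $L^2(\Gamma\backslash G)$ for convex cocompact subgroups $\Gamma$ of a rank one group $G$, with a restriction on the critical exponent for the Cayley plane. We prove the Plancherel theorem for every geometrically finite $\Gamma$ in every rank one group. The cusps are arbitrary and there is no condition on the critical exponent. We also continue the Eisenstein series meromorphically to $\mathbb C$ in this generality.

## 1. Introduction

Let $G$ be a connected linear reductive Lie group with compact centre and real rank one. Let $X=G/K$ be its symmetric space and $\Gamma\subset G$ a discrete subgroup.

### 1.1 Previous results

- **Lattices.** The decomposition of $L^2(\Gamma\backslash G)$ is due to Selberg and Langlands [La].
- **Convex cocompact groups.** The decomposition is due to Bunke and Olbrich [BO1], with refinements in [Ol, Bec]. For the Cayley plane they need the critical exponent to be less than half the volume entropy.
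- **Infinite volume with cusps, scalar Laplacian.** For real hyperbolic manifolds the spectral theory is due to Lax–Phillips [LP] and Perry [Pe]. Guillarmou and Mazzeo [GM] continued the resolvent. In general rank one, Li [Li] proved finiteness of the small eigenvalues.
- **Infinite volume with cusps, all bundles.** Bunke and Olbrich [BO2] continued the Eisenstein series, provided that $X$ is not the Cayley plane and all cusps are "regular", which is a real restriction in the quaternionic case. They write that they are "still quite far from showing a spectral decomposition". Becker [Bec] also records the Plancherel decomposition with cusps as unknown. The recent paper [SG] proves a strong spectral gap in the real hyperbolic case.

### 1.2 Notation

Write $G=KAN$, $P=MAN$, $o=K\in X$ and $S=\partial X=G/P=K/M$. Let $w\in K$ represent the nontrivial Weyl element. Put $a_t=\exp tH_0$, where $\operatorname{ad}H_0=j$ on $\mathfrak n_j$ and $\mathfrak n=\mathfrak n_1\oplus\mathfrak n_2$ with $\mathfrak n_1\neq0$. Let $2\rho=\dim\mathfrak n_1+2\dim\mathfrak n_2$ and $d(o,a_to)=|t|$. Define $\kappa(g)\in K$ and $H(g)\in\mathbb R$ by $g\in\kappa(g)a_{H(g)}N$. Compact groups have mass one, and $dg=e^{-2\rho r}dn\,dr\,dk$ for $g=na_rk$.

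For $\sigma\in\hat M$, let $\mathcal E_\sigma\subset\mathcal H_\sigma$ be the smooth and the $L^2$ sections of $\mathcal V_\sigma=K\times_MV_\sigma$. Extend $f\in\mathcal E_\sigma$ to $G$ by $f_s(ka_tn)=e^{-st}f(k)$. Left translation gives the principal series $\pi_s=\pi_{\sigma,s}$, which is unitary for $\operatorname{Re}s=\rho$. Let $\omega_\sigma(\nu)\,d\nu$, $\nu>0$, be the Plancherel measure of $G$ on the family $\pi_{\sigma,\rho+i\nu}$. Inner products are linear in the first variable.

Let $\Lambda$ be the limit set of $\Gamma$ and $\Omega=S\setminus\Lambda$. From now on $\Gamma$ is **geometrically finite**: every limit point is conical or bounded parabolic. Torsion is allowed. We use the following facts from [Bow].

- $\Gamma$ acts properly on $X\cup\Omega$.
- The parabolic points form finitely many orbits and carry an invariant family of disjoint horoballs.
- The stabilizer $\Gamma_p$ of a parabolic point is finitely generated and virtually nilpotent, and it acts cocompactly on $\Lambda\setminus\{p\}$.

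For each parabolic point choose $g_p\in G$ with $g_pP=p$, so that $g_p\in\Gamma g_q$ whenever $p\in\Gamma q$. Then $g_p^{-1}\Gamma_pg_p\subset NM$. We say that $p$ has *full rank* if this subgroup is cocompact. In that case let $v_p$ be its covolume. Let $V_\sigma^p\subset V_\sigma$ be the space fixed by its projection to $M$, with orthogonal projection $\operatorname{pr}_p$. Let $\mathcal Q$ be a set of representatives of the full rank orbits.

For $\operatorname{Re}s>2\rho$ define
$$\Sigma_sf=\sum_{\gamma\in\Gamma}\pi_s(\gamma)f\big|_\Omega,\qquad E_{q,s}f=\sum_{\gamma\in\Gamma/\Gamma_q}\operatorname{pr}_qf_s(\gamma g_q),\qquad \mathbf E_{\sigma,s}=\mathbf E_s=\big(\Sigma_s,(E_{q,s})_{q\in\mathcal Q}\big).$$
The transpose of $\Sigma_s$ is the extension map of [BO1]. The functions $g\mapsto\mathbf E_s\pi_s(g)f$ are the Eisenstein series.

Let $s=\rho+i\nu$, and let $U$ be a $\pi_s(\Gamma)$-invariant section over $\Omega$. Put $\|U\|^2_{\Gamma\backslash\Omega}=\int_\Omega\chi|U|^2$, where $\chi\ge0$ and $\sum_\gamma\chi\circ\gamma=1$. For $\nu>0$, let $\mathcal B_{\sigma,\nu}$ be the Hilbert space of pairs $(U,(\xi_q)_{q\in\mathcal Q})$ with $\xi_q\in V_\sigma^q$ and squared norm
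$$\omega_\sigma(\nu)\|U\|^2_{\Gamma\backslash\Omega}+\sum_q\omega_q|\xi_q|^2,\qquad \omega_q=\frac{\dim\sigma}{2\pi v_q}.$$
For a function $F$ on $G$ put $F^\Gamma(g)=\sum_\gamma F(\gamma g)$.

### 1.3 Results

**Theorem A.** The family $\mathbf E_{\sigma,s}:\mathcal E_\sigma\to C^\infty(\Omega,\mathcal V_\sigma)\oplus\bigoplus_qV_\sigma^q$ extends meromorphically to $\mathbb C$, with principal parts of finite rank. It has no poles with $\operatorname{Re}s=\rho$, $s\ne\rho$.

**Theorem B.** There is an invariant orthogonal decomposition $L^2(\Gamma\backslash G)=L^2_c\oplus L^2_d$ with the following properties.

**(a)** The map
$$F^\Gamma\longmapsto\big(\mathbf E_{\sigma,\rho+i\nu}\circ\pi_{\sigma,\rho+i\nu}(F)\big)_{\sigma,\nu},\qquad F\in C_c^\infty(G),$$
extends continuously to $L^2(\Gamma\backslash G)$. It vanishes on $L^2_d$ and is a unitary isomorphism
$$L^2_c\ \cong\ \bigoplus_{\sigma\in\hat M}\int^\oplus_{(0,\infty)}\operatorname{HS}(\mathcal H_\sigma,\mathcal B_{\sigma,\nu})\,d\nu .$$

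**(b)** $L^2_d$ is a Hilbert sum of irreducible representations. Those outside the discrete series have finite multiplicity, and their multiplicity spaces consist of invariant distributions supported on $\Lambda$. For each $\sigma$, the set of $\nu>0$ for which $\pi_{\sigma,\rho+i\nu}$ occurs has no finite accumulation point. Only finitely many of the other classes that occur contain a given $K$-type.

**(c)** If $\Omega\neq\emptyset$, no $\pi_{\sigma,\rho+i\nu}$ with $\nu>0$ occurs in $L^2_d$. If moreover $\Gamma$ acts faithfully on $X$, every discrete series representation occurs with infinite multiplicity.

Taking $K$-types gives the form of the main theorem of [BO1], now without its two hypotheses.

**Corollary.** Let $\Gamma$ be torsion-free with $\Omega\ne\emptyset$. The $L^2$ sections of any locally homogeneous bundle over $\Gamma\backslash X$ decompose under the centre of $U(\mathfrak g)$ as
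$$L^2_c\oplus L^2_{res}\oplus L^2_{scat}\oplus L^2_{cusp}.$$
The space $L^2_c$ is absolutely continuous and is diagonalized by Eisenstein series. The non-tempered part $L^2_{res}$ and the threshold part $L^2_{scat}$ are finite-dimensional. The discrete series part $L^2_{cusp}$ is a finite, possibly empty, sum of infinite-dimensional eigenspaces. There is no singular continuous spectrum.

**What is new.** To my knowledge, Theorem B is new for non-elementary groups of infinite covolume with cusps, even in real hyperbolic space. It also settles the remaining convex cocompact Cayley case. Theorem A removes the two geometric hypotheses of [BO2]. Unitary twists are included, by taking the graph of the twist in $G\times U(n)$. We do not treat the cusp expansions and non-unitary twists of [BO2], or the finer splitting of $L^2_d$ known in the convex cocompact case.

**Method.** We construct one Fredholm family $1-L_s$ on $S$. It continues $\mathbf E_s$, and it also shows that the invariant distributions occurring in the spectrum are determined by their boundary data.

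The operator $L_s$ is a smooth transfer operator of Bowen–Series type. Its analysis uses ideas of Ruelle [Ru] and, at the cusps, of Mayer [Ma]. As in [BO1], we start from Bernstein's abstract decomposition [Ber]. We compute the spectral measure by moving test functions to infinity and averaging, an idea of Bernstein used for spherical varieties in [SV, DKKS].

### 1.4 Standard results used

Facts (R1)–(R3) can be found in [Kn, Wa].

**(R1)** Let $\pi\in\hat G$ lie outside the discrete series. Then $\mathcal H_\pi^\infty$ is a continuous quotient of some $(\pi_{\sigma,s},\mathcal E_\sigma)$, and $\pi$ is of one of three types.

- *Principal:* $\pi=\pi_{\sigma,\rho+i\nu}$ with $\nu>0$. These are irreducible and pairwise inequivalent.
- *Threshold:* $\pi$ is one of the finitely many summands of $\pi_{\sigma,\rho}$.
- *Non-tempered:* $\pi$ is the unique irreducible quotient of $\pi_{\sigma,s}$ for some $s\in(\rho,2\rho]$.

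There are unitary intertwiners $J_\nu:\pi_{\sigma,\rho-i\nu}\to\pi_{\sigma^w,\rho+i\nu}$, strongly continuous in $\nu>0$. A $K$-type occurs in only finitely many $\mathcal E_\sigma$ and in only finitely many discrete series. For every $\pi\in\hat G$, the $N$-invariant continuous functionals on $\mathcal H_\pi^\infty$ form a finite-dimensional space.

**(R2)** Harish-Chandra's Plancherel theorem holds for $L^2(G)$. The density $\omega_\sigma$ is continuous, and $\omega_\sigma(\nu)\ge c_\sigma\nu^2/(1+\nu^2)$ with $c_\sigma>0$. We set $\omega_\sigma(-\nu)=\omega_{\sigma^w}(\nu)$.

**(R3)** The Schwartz space $\mathcal C(G)$ consists of the smooth functions whose two-sided derivatives are all $O(e^{-\rho t}t^{-\infty})$ on $Ka_tK$. It embeds continuously in $C_r^*(G)$ and contains the $K$-finite matrix coefficients of the discrete series. Each $F\in\mathcal C(G)$ is a limit in $\mathcal C(G)$ of functions $\beta_nF$ with $\beta_n\in C_c^\infty(G)$. The function $\Xi(g)=\langle\pi_{1,\rho}(g)1,1\rangle$ is $O((1+t)e^{-\rho t})$ on $Ka_tK$.

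**(R4)** [Ber] There are a $\sigma$-finite measure $\mu$ on $\hat G$ and a measurable field of Hilbert spaces $\mathcal M_\pi$, consisting of $\Gamma$-invariant continuous functionals on $\mathcal H_\pi^\infty$, with the following property. The bilinear forms
$$\hat\Phi_\pi(\phi,v)=\int_{\Gamma\backslash G}\Phi(g)\,\phi(\pi(g)v)\,dg,\qquad \Phi\in C_c^\infty(\Gamma\backslash G),$$
are Hilbert–Schmidt, and $\Phi\mapsto\hat\Phi$ extends to a unitary map of $L^2(\Gamma\backslash G)$ onto $\int^\oplus(\mathcal M_\pi\hat\otimes\mathcal H_\pi)^*d\mu$. For an atom $\pi$ of $\mu$, the dimension of $\mathcal M_\pi$ is the multiplicity of $\pi^*$, and by complex conjugation also that of $\pi$.

## 2. Sums over parabolic subgroups

### 2.1 Coordinates

Let $\delta_r$ denote the dilations of $N$ and $\bar N$, so that $a_txa_{-t}=\delta_{e^t}x$ for $x\in N$ and $a_t\bar na_{-t}=\delta_{e^{-t}}\bar n$ for $\bar n\in\bar N$. We use the charts $\bar n\mapsto\bar nP$ and $x\mapsto xwP$. The second identifies $N$ with $S\setminus\{P\}$. In these charts
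$$(\pi_s(a_t)f)_s(\bar n)=e^{st}f_s(\delta_{e^t}\bar n),\qquad(\pi_s(a_t)f)_s(xw)=e^{-st}f_s((\delta_{e^{-t}}x)w).\tag{1}$$

For $x\ne1$, the Bruhat decomposition $xw\in\iota(x)m(x)a_{2\log|x|}N$ defines smooth maps $\iota$, $m$ and $|\cdot|$ with values in $\bar N$, $M$ and $(0,\infty)$. They are homogeneous of degrees $-1$, $0$ and $1$. Thus $|\cdot|$ is an $M$-invariant homogeneous quasi-norm, and
$$f_s((\delta_{1/\epsilon}x)w)=\epsilon^{2s}|x|^{-2s}\sigma(m(x))^{-1}f_s(\delta_\epsilon\iota(x)).\tag{2}$$
In particular $e^{H(xw)}\asymp(1+|x|)^2$.

Fix a $K$-invariant metric and connection on $S$ and $\mathcal V_\sigma$. Let $C^l$ be the space of $C^l$ sections, with norm $\|f\|_l=\sum_{j\le l}\sup|\nabla^jf|$. Put $|g'(x)|=e^{-H(gk)}$ for $x=kM$. The chain rule gives
$$|\nabla^l\pi_s(g^{-1})f|(x)\le|g'(x)|^{\operatorname{Re}s}\|D_xg\|^l\,|\nabla^lf|(gx)+C_{g,s,l}\|f\|_{l-1},\tag{3}$$
with no last term when $l=0$.

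Let $g=k_1a_tk_2$ with $t\ge0$, and let $x$ stay a fixed distance away from the repelling point $k_2^{-1}wP$. Then (1) gives, uniformly in $g$ and locally uniformly in $s$,
$$|g'(x)|\asymp e^{-t},\qquad\|D_xg\|\lesssim e^{-t},\qquad|\nabla^l\pi_s(g^{-1})f|(x)\lesssim e^{-t\operatorname{Re}s}\sum_{j\le l}e^{-jt}|\nabla^jf|(gx).\tag{4}$$

The series $\sum_\gamma e^{-\operatorname{Re}s\,d(o,\gamma o)}$ converges for $\operatorname{Re}s>2\rho$. By (4) it dominates $\Sigma_s$ on compact subsets of $\Omega$. It also dominates $E_{q,s}$, because $H(\gamma g_q)$ is the signed distance from $o$ to the horosphere $\gamma g_qNo$, and each point of that horosphere is within bounded distance of $\gamma\Gamma_qo$.

### 2.2 Cusps

When studying a single parabolic point we conjugate $\Gamma$ so that $g_p=1$. For $\gamma\in\Gamma_p\cap xM$ with $x\in N$, put $\langle\gamma\rangle=1+|x|$. The first lemma is a form of Auslander's theorem.

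**Lemma 1.** After conjugation by an element of $N$, the group $\Gamma_p$ has a finite index subgroup $\{\exp(Y)\tau(Y):Y\in\mathcal L\}$. Here $\mathcal L$ is an additive lattice in a subalgebra $\mathfrak n_0\subset\mathfrak n$, and $\tau$ is a homomorphism from $(\mathcal L,+)$ to a torus $T\subset M$.

*Proof.* The Zariski closure of $\Gamma_p$ in $NM$ has nilpotent identity component. This component is a direct product $N_0\times T$ of a connected subgroup of $N$ and a compact torus. We conjugate $T$ into $M$.

A torsion-free finite index subgroup of $\Gamma_p\cap N_0T$ projects isomorphically onto a discrete Zariski dense subgroup of $N_0$, that is, onto a lattice. Passing to finite index, this lattice is $\exp\mathcal L$ for an additive lattice $\mathcal L$ [CG, §5.4]. The $T$-component is a homomorphism, so it kills the commutators $\exp[Y,Y']$. Since
$$\exp(2Y)\exp(2Y')=\exp(2Y+2Y')\,(\exp[Y,Y'])^2,$$
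replacing $\mathcal L$ by $2\mathcal L$ makes it additive. ∎

Let $\mathfrak v$ be the projection of $\mathfrak n_0$ to $\mathfrak n_1$, and let $\mathfrak z=\mathfrak n_0\cap\mathfrak n_2$. For a suitable linear map $\lambda:\mathfrak v\to\mathfrak n_2$, the elements of $\mathfrak n_0$ are
$$Y=y_1+\lambda(y_1)+y_2,\qquad y=y_1+y_2\in\mathfrak v\oplus\mathfrak z.$$
Write $|y|=|\exp y|$. Then $1+|\exp Y|\asymp1+|y|$. With $Q_p=\dim\mathfrak v+2\dim\mathfrak z$, it follows that
$$\#\{\gamma\in\Gamma_p:\langle\gamma\rangle\le R\}=O(R^{Q_p}).\tag{5}$$
We have $Q_p\le2\rho$, with equality exactly when $p$ has full rank.

**Lemma 2.** There is $0\le\psi_p\in C_c^\infty(S\setminus\{p\})$ with $\Psi_p:=\sum_{\gamma\in\Gamma_p}\psi_p\circ\gamma\le1$ and the following properties. The support $\Omega_p$ of $1-\Psi_p$ in $S\setminus\{p\}$ lies in $\Omega$. The sets $\gamma\Omega_p$, $\gamma\in\Gamma/\Gamma_p$, are disjoint and locally finite in $\Omega$. If $p$ has full rank, then $\Omega_p=\emptyset$.

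*Proof.* Put $D(x,y)=|x^{-1}y|$ on $N$. Write $\gamma\in\Gamma\setminus\Gamma_p$ as $n_1ma_rwn_2$. It maps $n_2^{-1}a_{r/2}o$ to $n_1a_{r/2}o$, so disjointness of the horoballs bounds $r$ from above. Homogeneity of $\iota$ gives
$$D(\gamma p,\gamma x)\,D(\gamma^{-1}p,x)\asymp e^r,$$
so the left side is at most a constant $C$.

Fix $R>\sqrt C$ and let $O=\{x:D(y,x)\ge R\text{ for all }y\in\Lambda\setminus\{p\}\}$. Then $\gamma O\cap O=\emptyset$ for $\gamma\notin\Gamma_p$.

Suppose that $x$ lies in a fixed compact subset of $\Omega$, that $\gamma\notin\Gamma_p$, and that $\gamma x\in O$. Multiply $\gamma$ on the left by an element of $\Gamma_p$ to bring $\gamma p$ into a fixed compact subset of $N$. The inequality then puts $\gamma x$ in a fixed compact subset of $O\subset\Omega$. Only finitely many $\gamma$ do this, which proves local finiteness.

Finally, $N\setminus O$ is relatively compact modulo $\Gamma_p$. Choose $\psi_p$ so that $\Psi_p=1$ on this set, and on all of $N$ in the full rank case. ∎

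Put $\Sigma_s^pf=\sum_{\gamma\in\Gamma_p}\pi_s(\gamma)f$, a section over $S\setminus\{p\}$.

**Lemma 3.** Let $\psi\in C_c^\infty(S\setminus\{p\})$.

**(a)** For $\gamma\in\Gamma_p$ and $x\in\operatorname{supp}\psi$ we have $|\gamma'(x)|\asymp e^{-d(o,\gamma o)}\asymp\langle\gamma\rangle^{-2}$ and $\|D_x\gamma\|\lesssim\langle\gamma\rangle^{-2}$. If $0\le l'\le l$ and the derivatives of $f\in C^l$ of order less than $l'$ vanish at $p$, then, locally uniformly in $s$,
$$\|\psi\,\pi_s(\gamma^{-1})f\|_l\lesssim\langle\gamma\rangle^{-2\operatorname{Re}s-l'}\|f\|_l.$$

**(b)** For smooth $f$, the section $\psi\Sigma_s^pf$ extends meromorphically to $\mathbb C$, with at most simple poles in $\frac12(Q_p-\mathbb N_0)$.

*Proof.* (a) The repelling points of the elements $\gamma$ tend to $p$. By (2), $|\gamma'(x)|\asymp\langle\gamma\rangle^{-2}$ and $\operatorname{dist}(\gamma x,p)\lesssim\langle\gamma\rangle^{-1}$. Now use (4) and the Taylor estimate
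$$|\nabla^jf|(\gamma x)\lesssim\langle\gamma\rangle^{-\max(l'-j,0)}\|f\|_l.$$

(b) It suffices to sum over the subgroup of Lemma 1, and we may discard or add finitely many entire terms. Let $\gamma=\exp(Y)\tau(Y)$, and let $Z$ range over a bounded subset of $\mathfrak n$. Then
$$f_s(\gamma\exp(Z)w)=\sigma(w^{-1}\tau(Y)w)^{-1}f_s(\exp(Y)\exp(Z')w),\qquad Z'=\operatorname{Ad}(\tau(Y))Z.$$
Put $\epsilon=|y|^{-1}$ and $\theta=\delta_\epsilon y$. Then
$$\delta_\epsilon(\exp Y\exp Z')=\exp\Big(\theta+\epsilon\big(\lambda(\theta_1)+Z_1'+\tfrac12[\theta_1,Z_1']\big)+\epsilon^2Z_2'\Big).$$
By (2), $f_s(\exp(Y)\exp(Z')w)$ is therefore $\epsilon^{2s}$ times a function that is entire in $s$ and smooth in $(\epsilon,\theta,Z')$ near $\epsilon=0$. Its Taylor coefficients in $\epsilon$ are polynomials in $Z'$.

The Taylor remainder of order $n$ is summable over $\mathcal L$, with all $Z$-derivatives, when $2\operatorname{Re}s+n>Q_p$. Decompose $V_\sigma$ and the polynomials under $T$. The other terms then become finitely many polynomials in $Z$ multiplied by series
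$$\sum_{y\ne0}\chi(y)|y|^{-\zeta}b(s,\theta),\qquad\zeta=2s+j,\quad0\le j<n.$$
Here $y$ runs over a lattice in $\mathfrak v\oplus\mathfrak z$, $\chi$ is a unitary character of that lattice, and $b$ is entire in $s$ and smooth in $\theta$.

Choose $\beta\in C_c^\infty(0,\infty)$ with $\int\beta(r)\,dr/r=1$, and put $b_1(y)=\beta(|y|)|y|^{-\zeta}b(s,\theta)$. The series equals
$$\int_0^\infty R^{-\zeta}\sum_y\chi(y)\,b_1(\delta_{1/R}y)\,\frac{dR}R .$$
The inner sum vanishes for small $R$. By Poisson summation it is $c(s)R^{Q_p}+O(R^{-\infty})$ for large $R$, locally uniformly in $s$, with $c$ entire. So the series continues to $\mathbb C$ with at most a simple pole at $\zeta=Q_p$. ∎

Split a section into a smooth representative of its $(l-1)$-jet at $p$ and a remainder. Lemma 3 and (5) then show that $\psi\Sigma_s^p$ is a meromorphic family of bounded operators on $C^l$ for $\operatorname{Re}s>\rho-l/2$, with residues of finite rank.

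## 3. The transfer operator

Say that $\gamma$ *contracts* on a set if $|\gamma'|\le\frac12$ and $\|D\gamma\|\le\frac12$ there.

If $x=kP$ is a conical limit point, there are elements $ka_{t_n}b_n\in\Gamma$ with $t_n\to\infty$ and $b_n$ bounded. By (1), some $\gamma_x\in\Gamma$ contracts on $\gamma_x^{-1}U_x$ for a neighbourhood $U_x$ of $x$.

If $p$ is parabolic, Lemma 3(a) gives a neighbourhood $U_p$ such that every $\gamma\in\Gamma_p$ contracts on $\operatorname{supp}\psi_p\cap\gamma^{-1}U_p$.

Finitely many of these neighbourhoods cover $\Lambda$. Choose a smooth partition of unity
$$1=\chi_0+\sum_{x\in\mathcal X}\chi_x+\sum_{p\in\mathcal P}\chi_p$$
subordinate to $\Omega$ and these neighbourhoods. Define
$$L_sf=\sum_{x\in\mathcal X}\pi_s(\gamma_x^{-1})(\chi_xf)+\sum_{p\in\mathcal P}\psi_p\,\Sigma_s^p(\chi_pf).$$
Let $C^l_{\mathcal P}\subset C^l$ be the subspace of sections whose $(l-1)$-jets vanish on $\mathcal P$.

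**Proposition 4.** Fix $R>0$ and let $l$ be sufficiently large. On $\operatorname{Re}s>-R$, both $L_s$ and $(1-L_s)^{-1}$ are meromorphic families on $C^l$ with principal parts of finite rank. The restriction of $L_s$ to $C_{\mathcal P}^l$ is holomorphic, and $(1-L_s)C^l_{\mathcal P}$ has finite codimension in $C^l$ for every such $s$.

*Proof.* Let $\Pi$ be a finite rank projection on $C^l$ with kernel $C^l_{\mathcal P}$ and range consisting of smooth sections. By Lemma 3, $L_s\Pi$ is meromorphic of finite rank, and $L'_s=L_s(1-\Pi)$ is holomorphic and given by a norm convergent series.

Each term of $L_s$ has the form $\beta_\alpha\pi_s(\gamma_\alpha^{-1})$, where $0\le\beta_\alpha\le1$ and $\gamma_\alpha$ contracts on $\operatorname{supp}\beta_\alpha$. Put
$$\vartheta(a,l)=\sum_\alpha\ \sup_{\operatorname{supp}\beta_\alpha}|\gamma_\alpha'|^a\,\|D\gamma_\alpha\|^l .$$
By Lemma 3(a) and (5), this is finite when $a+l>\rho$. It decreases in $a$, and by dominated convergence it tends to zero as $a\to\infty$ or $l\to\infty$. Take $l$ so large that $\vartheta(-R,l)\le\frac14$.

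Fix $s$. On $C^l_{\mathcal P}$, split off a tail of the series of norm at most $\frac14$, and apply (3) to the finitely many remaining terms. Since $\|\Pi f\|_l\lesssim\|f\|_{l-1}$, we obtain
$$\|L_s'f\|_l\le\tfrac12\|f\|_l+C_s\|f\|_{l-1}\qquad(f\in C^l).$$
Hence $\|f\|_l\le2\|(1-cL'_s)f\|_l+2C_s\|f\|_{l-1}$ for $0\le c\le1$. The inclusion $C^l\to C^{l-1}$ is compact, so each $1-cL_s'$ is semi-Fredholm. By continuity of the index, $1-L'_s$ is Fredholm of index zero. This proves the last assertion.

For large $\operatorname{Re}s$, the norm of $L_s$ on $C^0$ is at most $\vartheta(\operatorname{Re}s,0)<1$. Then $1-L_s$ is injective on $C^l$, and hence invertible.

We now apply the meromorphic Fredholm theorem [GS]. It says that a meromorphic family on a connected domain, with finite rank principal parts and Fredholm constant terms, has an inverse of the same kind if it is invertible at one point. ∎

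The inverses for different $l$ agree, so $(1-L_s)^{-1}$ is a meromorphic family on $\mathcal E_\sigma$ over all of $\mathbb C$. Let $\mathcal D_\sigma$ be the union of its poles with $\rho-\frac12\mathbb N_0$. This is a closed discrete subset of $\mathbb C$, and $1-L_s$ is bijective on $\mathcal E_\sigma$ for $s\notin\mathcal D_\sigma$.

**Meromorphic continuation of $\mathbf E_s$.** For $\operatorname{Re}s>2\rho$, the map $\mathbf E_s$ is defined on bounded Borel sections and is $\Gamma$-invariant. Set $\Psi_p(p)=0$. Absolute convergence gives
$$\mathbf E_s(\Psi_p\chi_pf)=\sum_{\gamma\in\Gamma_p}\mathbf E_s\big((\psi_p\circ\gamma)\chi_pf\big)=\mathbf E_s\big(\psi_p\Sigma^p_s(\chi_pf)\big).$$
Consequently
$$\mathbf E_s(1-L_s)f=\mathbf E_s\Big(\chi_0f+\sum_{p\in\mathcal P}(1-\Psi_p)\chi_pf\Big).$$
On $\Lambda$, the function $1-\Psi_p$ is the indicator function of $p$. So the right side equals $\mathbf A_sf=(A_sf,(A_{q,s}f)_q)$, where
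$$A_sf=\Sigma_s(\chi_0f)+\sum_{p\in\mathcal P}\ \sum_{\gamma\in\Gamma/\Gamma_p}\pi_s(\gamma)\big[(1-\Psi_p)\Sigma_s^p(\chi_pf)\big],$$
$$A_{q,s}f=\sum_{p\in\mathcal P\cap\Gamma q}\operatorname{pr}_q(\chi_pf)_s(g_p).$$
The sum $\Sigma_s(\chi_0f)$ is locally finite on $\Omega$, and so are the sums over $\Gamma/\Gamma_p$, by Lemma 2. By Lemma 3, $\mathbf A_s$ is therefore meromorphic on $\mathbb C$ with residues of finite rank. Hence
$$\mathbf E_s=\mathbf A_s(1-L_s)^{-1}\tag{6}$$
is the required continuation. The last sentence of Theorem A is proved in §7.

## 4. Distributions that occur in the spectrum

For $F\in C_c^\infty(G)$ and smooth $v$, (R4) reads
$$\widehat{F^\Gamma}_\pi(\phi,v)=\phi(\pi(F)v).\tag{7}$$
Suppose that $F_n^\Gamma\to F^\Gamma$ in $L^2$. Passing to an almost everywhere convergent subsequence, (7) persists for almost every $\pi$ such that $\pi(F_n)v\to\pi(F)v$ in $\mathcal H_\pi^\infty$ for all smooth $v$. In particular (7) holds for $F\in C_c(G)$.

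**Lemma 5.** For almost every $\pi$ there is a continuous seminorm $\|\cdot\|_*$ on $\mathcal H^\infty_\pi$ such that
$$|\phi(v)|\le\|\phi\|\|v\|_*,\qquad|\phi(\pi(g_pa_t)v)|\le(1+t)e^{Q_pt/2}\|\phi\|\|v\|_*\tag{8}$$
for all $\phi\in\mathcal M_\pi$, all parabolic points $p$, and all $t\in\mathbb N$.

*Proof.* A local parametrix for a high power of an invariant Laplacian on $G$ gives $F_1,F_2\in C_c(G)$ and $D_1,D_2\in U(\mathfrak g)$, independent of $\pi$, with $v=\sum_j\pi(F_j)\pi(D_j)v$. Put $\Phi_{j,g}=F_j(g^{-1}\cdot)^\Gamma$. By (7),
$$|\phi(\pi(g)v)|\le\|\phi\|\sum_j\|(\hat\Phi_{j,g})_\pi\|\,\|\pi(D_j)v\| .$$
Taking $g=1$ gives the first bound.

We have $\|\Phi_{j,g}\|^2\lesssim\#\{\gamma:g^{-1}\gamma g\in C\}$ for a fixed compact set $C$. Let $g=g_pa_t$ with $t$ large. The elements counted lie in $\Gamma_p$, because the horoballs are disjoint, and they satisfy $\langle\gamma\rangle\lesssim e^t$. By (5) there are $O(e^{Q_pt})$ of them. Therefore
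$$\sum_{t\in\mathbb N}(1+t)^{-2}e^{-Q_pt}\|(\hat\Phi_{j,g_pa_t})_\pi\|^2$$
is $\mu$-integrable, and so finite almost everywhere. There are only finitely many orbits of points $p$. ∎

We discard the exceptional null set. For $\pi$ outside the discrete series, (R1) lets us regard $\phi\in\mathcal M_\pi$ as a $\pi_s(\Gamma)$-invariant functional on $\mathcal E_\sigma$, with $\operatorname{Re}s\ge\rho$. By (8), all $\phi\in\mathcal M_\pi$ are continuous on a single space $C^l$. In the rest of this section $\phi$ is such a functional.

Fix a parabolic point and conjugate so that $g_p=1$. Choose $\eta\in C_c^\infty(\bar N)$ with $0\le\eta\le1$ and $\eta=1$ near $1$. The cutoffs $\eta_t(\bar nP)=\eta(\delta_{e^t}\bar n)$, $t\in\mathbb N$, shrink to $p$.

**Lemma 6.** Let $f\in\mathcal E_\sigma$. If $2\operatorname{Re}s>Q_p$ or $f(p)=0$, then
$$\phi(f)-\phi(\psi_p\Sigma_s^pf)=\lim_{t\to\infty}\phi\big((1-\Psi_p)(1-\eta_t)f\big).$$

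*Proof.* The section $f^t=(1-\eta_t)f$ has compact support in $S\setminus\{p\}$. Invariance gives $\phi(\Psi_pf^t)=\phi(\psi_p\Sigma^p_sf^t)$, since only finite sums occur. It remains to show that $\phi(\eta_tf)\to0$ and that $\psi_p\Sigma_s^p(\eta_tf)\to0$ in $\mathcal E_\sigma$.

By (1), $\eta_tf=e^{-st}\pi_s(a_t)v_t$, where $(v_t)_s(\bar n)=\eta(\bar n)f_s(\delta_{e^{-t}}\bar n)$. The $v_t$ are bounded in $\mathcal E_\sigma$, and they are $O(e^{-t})$ if $f(p)=0$. So (8) gives the first limit.

In the chart $N$ we have $\eta_t=\eta_0\circ\delta_{e^{-t}}$, and $\eta_0$ is constant outside a compact set. Thus each left-invariant derivative of $\eta_t$ is bounded uniformly in $t$. It follows that the functions $\eta_t\circ\gamma$, $\gamma\in\Gamma_p$, are uniformly bounded in $C^l(\operatorname{supp}\psi_p)$. Lemma 3(a), with $l'=0$ or $1$, bounds the terms of $\psi_p\Sigma_s^p(\eta_tf)$ by a summable sequence independent of $t$. Each term vanishes for large $t$. This gives the second limit. ∎

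Suppose that $p$ has full rank and $s\ne\rho$. By Lemma 6 there is a linear form $c_p(\phi)$ on $V_\sigma$ such that
$$\phi(f)=\phi(\psi_p\Sigma_s^pf)+c_p(\phi)\big(f_s(g_p)\big)\qquad(f\in\mathcal E_\sigma).\tag{9}$$
Since $\Sigma_s^p\pi_s(\gamma)=\Sigma^p_s$ for $\gamma\in\Gamma_p$, we have $c_p(\phi)=c_p(\phi)\circ\operatorname{pr}_p$. The first term on the right of (9) is independent of the choice of $\psi_p$, because $\Sigma_s^pf$ is $\Gamma_p$-invariant. Hence $c_p(\phi)=c_q(\phi)$ for $p\in\Gamma q$. By (8), $c_p$ is bounded on $\mathcal M_\pi$.

**Proposition 7.**

**(a)** Suppose that $s$ is real and $\phi|_\Omega=0$. If $s>\rho$, then $\phi\circ(1-L_s)=0$. If $s=\rho$, then $\phi$ annihilates $(1-L_\rho)C^l_{\mathcal P}$ for large $l$.

**(b)** Let $s=\rho+i\nu$ with $\nu>0$. Then $\mathbf A_s$ maps $\mathcal E_\sigma$ into $\mathcal B_{\sigma,\nu}$. Suppose that $\phi(u)=\langle u,U\rangle$ for $u\in C_c^\infty(\Omega,\mathcal V_\sigma)$, where $U$ is invariant and $\|U\|_{\Gamma\backslash\Omega}<\infty$. Then
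$$\phi((1-L_s)f)=\langle A_sf,U\rangle_{\Gamma\backslash\Omega}+\sum_{q\in\mathcal Q}c_q(\phi)(A_{q,s}f).$$

*Proof.* By invariance,
$$\phi((1-L_s)f)=\phi(\chi_0f)+\sum_{p\in\mathcal P}\big[\phi(\chi_pf)-\phi(\psi_p\Sigma_s^p(\chi_pf))\big].\tag{10}$$
Part (a) follows from Lemma 6 and the density of smooth sections in $C^l_{\mathcal P}$.

For (b), let $p$ have smaller rank, and put $u_p=\sum_{\gamma\in\Gamma_p}\pi_{1,\rho}(\gamma)1$. Then $\sum_{\gamma\in\Gamma_p}|\pi_s(\gamma)(\chi_pf)|\le\|f\|_0\,u_p$. Unfolding gives
$$\int_{\Gamma_p\backslash(S\setminus\{p\})}u_p^2=\sum_{\gamma\in\Gamma_p}\Xi(\gamma)\lesssim\sum_{\gamma\in\Gamma_p}\langle\gamma\rangle^{-2\rho}\log(2\langle\gamma\rangle),$$
which is finite because $Q_p<2\rho$. With Lemma 2 this shows that $A_sf$ is square integrable on $\Gamma\backslash\Omega$.

By Cauchy–Schwarz it also shows that $\int_{\Omega_p}|f||U|<\infty$. Lemma 6 and dominated convergence therefore identify the bracket at $p$ in (10) with $\langle(1-\Psi_p)\chi_pf,U\rangle$. By unfolding, this is the pairing on $\Gamma\backslash\Omega$ of the $p$-term of $A_sf$ with $U$.

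Likewise $\phi(\chi_0f)=\langle\Sigma_s(\chi_0f),U\rangle_{\Gamma\backslash\Omega}$. The brackets at full rank points are given by (9). ∎

## 5. Distributions supported on the limit set

**Lemma 8.**

**(a)** All $\phi\in\mathcal M_\pi$ vanish on $\Omega$ for almost every non-tempered $\pi$, and for every principal or threshold $\pi$ that is an atom of $\mu$.

**(b)** If $\Omega\ne\emptyset$ and $\pi$ is a principal atom, then $\mathcal M_\pi=0$.

*Proof.* (a) Finitely many translates of the chart $\bar N$ cover $S$. By conjugation it suffices to work in $\bar N$. Take a scalar function $u\in C_c^\infty(\bar N\cap\Omega)$ and $\beta\in C_c^\infty(G)$, and put
$$F_t(g)=e^{\rho t}\int_{\bar N}u(\bar n)\,\beta(a_{-t}\bar n^{-1}g)\,d\bar n,\qquad t\ge0.$$
In the double integral for $\|F_t\|^2$, the product $\bar n_1^{-1}\bar n_2$ is confined to a set of measure $O(e^{-2\rho t})$. So $\|F_t\|$ is bounded. The supports of the $F_t$ project into a fixed compact subset of $X\cup\Omega$ and converge to $\operatorname{supp}u$. Since $\Gamma$ acts properly on $X\cup\Omega$, the functions $F_t^\Gamma$ are bounded in $L^2$ and tend weakly to zero.

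Let $v\in\mathcal E_\sigma$, and suppose that $v'=\pi_s(\beta)v$ has compact support in the chart. By (1), $e^{(2\rho-s)t}\pi_s(a_t)v'$ is an approximate identity on $\bar N$ with total mass $\xi=\int_{\bar N}v'_s\in V_\sigma$. Hence
$$\phi(\pi_s(F_t)v)=e^{(s-\rho)t}\big(\phi(u\otimes\xi)+o(1)\big).$$

By Fatou's lemma, $\liminf_{t\in\mathbb N}\|(\widehat{F_t^\Gamma})_\pi\|<\infty$ for almost every $\pi$. If $s>\rho$, this forces $\phi(u\otimes\xi)=0$. If $\pi$ is an atom, the left side tends to zero by weak convergence, and the same conclusion holds for $\operatorname{Re}s=\rho$. Now let $u$ range over a countable dense set and $\beta$ over a countable approximate identity. The resulting vectors $\xi$ span $V_\sigma$, which proves (a).

(b) This is a variant of the uniqueness argument of van den Ban and Schlichtkrull used in [BO1]. Conjugate so that $P\in\Omega$. By (a), $\phi$ has compact support in the chart $N$. Let $\mathbf 1_\xi$ denote the constant function $\xi$ in that chart. For arbitrary $v$, the second formula in (1) gives
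$$\phi(\pi_s(F_t)v)=e^{(\rho-s)t}\Big(\int u(\bar n)\,\phi\big(\pi_s(\bar n)\mathbf 1_{v'(w)}\big)\,d\bar n+o(1)\Big).$$
The left side tends to zero. Hence $\phi(\pi_s(\bar n)\mathbf 1_\xi)=0$ for all $\xi$ and all $\bar n$ near $1$.

Let $\mathcal R_j$ be the space of $V_\sigma$-valued polynomials on $N$ that are homogeneous of degree $j$ for the dilations. By (1), it is the eigenspace of $H_0$ on $C^\infty(N,V_\sigma)$ with eigenvalue $-(s+j)$. So $\mathcal R=\bigoplus_j\mathcal R_j$ is a $\mathfrak g$-module. Differentiating in $\bar n$, we see that $\phi$ annihilates $\mathcal R'=U(\bar{\mathfrak n})\mathcal R_0=U(\mathfrak g)\mathcal R_0$.

Suppose that $\mathcal R/\mathcal R'\ne0$, and let $j>0$ be its lowest degree. The component of degree $j$ is killed by $\mathfrak n$. The Casimir operator therefore acts on it by
$$(s+j)^2-2\rho(s+j)+\mathrm{Cas}_M,$$
where $\mathrm{Cas}_M$ has real eigenvalues. For $s=\rho+i\nu$, the eigenvalues of this expression have imaginary part $2\nu j\neq0$. But the Casimir operator acts on all local sections by a real scalar, namely its value in $\pi_s$. This is a contradiction.

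So $\phi$ annihilates all polynomials. Since it has compact support, $\phi=0$. ∎

**Corollary 9.** The non-tempered and threshold representations together contribute a subrepresentation $L^2_0$ whose $K$-isotypic components are finite-dimensional.

*Proof.* Fix $\sigma$. By Lemma 8 and Proposition 7(a), for almost every non-tempered $\pi$ the space $\mathcal M_\pi$ annihilates the range of $1-L_s$. So it is zero unless $s$ lies in the finite set $\mathcal D_\sigma\cap(\rho,2\rho]$. At those points, and at $s=\rho$, it annihilates a subspace of finite codimension in $C^l$, by Proposition 4. Hence it is finite-dimensional. Only finitely many $\sigma$ contribute to a given $K$-type. ∎

## 6. The spectral measure on the principal series

Fix $\sigma$, and write $\pi^\nu=\pi_{\sigma,\rho+i\nu}$ and $\mathcal M_\nu=\mathcal M_{\pi^\nu}$. Let $PW_0$ be the space of Schwartz functions $h$ on $\mathbb R$ such that $h(0)=0$ and $\check h(r)=\int h(\nu)e^{i\nu r}d\nu$ has compact support. Put $h_t(\nu)=e^{i\nu t}h(\nu)$. Write $u\otimes z^*$ for the operator $v\mapsto\langle v,z\rangle u$.

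**Lemma 10.** Let $u,z\in\mathcal E_\sigma$ and $h\in PW_0$. Then
$$F_h(g)=\int_{\mathbb R}h(\nu)\,\langle u,\pi^\nu(g)z\rangle\,d\nu$$
belongs to $\mathcal C(G)$. It acts by zero in the discrete series, and for every $\nu>0$
$$\pi_{\sigma',\rho+i\nu}(F_h)=\delta_{\sigma',\sigma}\frac{h(\nu)}{\omega_\sigma(\nu)}\,u\otimes z^*+\delta_{\sigma',\sigma^w}\frac{h(-\nu)}{\omega_\sigma(-\nu)}\,J_\nu u\otimes(J_\nu z)^*.\tag{11}$$
Any neighbourhood of $\operatorname{supp}u$ in $X\cup S$ contains the projection of $\operatorname{supp}F_{h_t}$ for large $t$.

*Proof.* Compute the inner product in the chart $N$ and substitute $x=\delta_{1/\epsilon}y$, where $\epsilon=e^{-t/2}$. By (1) and (2), with $s=\rho+i\nu$,
$$\langle u,\pi^\nu(a_t)z\rangle=c\,e^{-\rho t}\int_N|y|^{-2s}\big\langle\sigma(m(y))^{-1}u_s(\delta_\epsilon\iota(y)),\,z_s((\delta_\epsilon y)w)\big\rangle\,dy.$$
The integrand depends on $\nu$ only through a factor $e^{i\nu r}$, where
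$$r=H((\delta_\epsilon y)w)-2\log|y|-H(\delta_\epsilon\iota(y))=2\log\frac{1+\epsilon|y|}{\epsilon+|y|}+O(1).$$
Integration against $h$ replaces this factor by $\check h(r)$. For small $\epsilon$, this confines $y$ to a fixed compact subset of $N\setminus\{1\}$. There the integrand is smooth up to $\epsilon=0$, where it equals
$$|y|^{-2\rho}\,\check h(-2\log|y|)\,\langle\sigma(m(y))^{-1}u(1),z(w)\rangle.$$
In polar coordinates the integral of this function is a multiple of $\int\check h=2\pi h(0)=0$.

Hence $F_h=O(e^{-(\rho+1/2)t})$ on $Ka_tK$, since the estimate is uniform over $K$-translates of $u$ and $z$. Derivatives of $F_h$ are finite sums of functions of the same form, with $h$ multiplied by polynomials. So $F_h\in\mathcal C(G)$.

For $F\in C_c^\infty(G)$ we have $\langle F_h,F\rangle=\int h(\nu)\langle u,\pi^\nu(F)z\rangle\,d\nu$. This is the Plancherel pairing of the right side of (11) with the transform of $F$. That right side is square integrable by (R2). So $F_h$ has no discrete series component, and (11) holds for almost every $\nu$. Both sides are weakly continuous in $\nu$, so (11) holds for every $\nu>0$.

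Finally,
$$F_{h_t}(g)=\int_K\check h\big(t+H(g^{-1}k)\big)\,e^{-\rho H(g^{-1}k)}\,\langle u(k),z(\kappa(g^{-1}k))\rangle\,dk .$$
This vanishes unless $go$ lies in a horoball based in $\operatorname{supp}u$ at distance $t-O(1)$ from $o$. These horoballs shrink uniformly to their base points. ∎

**Proposition 11.** Let $u\in C_c^\infty(\Omega,\mathcal V_\sigma)$ and $\xi_q\in V_\sigma^q$. For $\nu>0$ define $\ell_\nu\in\mathcal M_\nu^*$ by
$$\ell_\nu(\phi)=\omega_\sigma(\nu)^{-1}\phi(u)+\sum_q\omega_q^{-1}c_q(\phi)(\xi_q),$$
and for $\nu\ne0$ put
$$\varrho(\nu)=\omega_\sigma(\nu)^{-1}\|\Sigma_{\rho+i\nu}u\|^2_{\Gamma\backslash\Omega}+\sum_q\omega_q^{-1}|\xi_q|^2 .$$
Then $\|\ell_\nu\|^2\,d\mu(\pi^\nu)=\varrho(\nu)\,d\nu$ as measures on $(0,\infty)$.

*Proof.* Fix a $K$-finite unit vector $z\in\mathcal E_\sigma$ and $h\in PW_0$. Define
$$W_{q,h}(g_qna_rk)=e^{\rho r}\,\check h(-r)\,\langle\xi_q,z(k^{-1})\rangle,\qquad\Theta_{q,h}=\sum_{\gamma\in\Gamma_q\backslash\Gamma}W_{q,h}(\gamma\,\cdot)\in C_c^\infty(\Gamma\backslash G).$$
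For large $t$ put
$$\Phi_t=F_{h_t}^\Gamma+\sum_q\Theta_{q,h_t}.$$
The first summand is supported over a fixed compact subset of $X\cup\Omega$. The others are supported arbitrarily deep in distinct cusps. So the supports are disjoint for large $t$, and they leave every compact subset of $\Gamma\backslash G$. We compute $\|\Phi_t\|^2$ in two ways.

*Step 1: direct computation.* For large $t$, Schur orthogonality gives
$$\|\Theta_{q,h_t}\|^2=v_q\,\|\check h\|^2\,\frac{|\xi_q|^2}{\dim\sigma}=\omega_q^{-1}|\xi_q|^2\int|h|^2d\nu .$$
Next, $\|F_{h_t}^\Gamma\|^2=\sum_\gamma\langle F_{h_t}(\gamma^{-1}\cdot),F_{h_t}\rangle$. For large $t$, only the finitely many $\gamma$ with $\gamma\operatorname{supp}u\cap\operatorname{supp}u\ne\emptyset$ contribute. Evaluate each term by (R2) and (11). The cross terms contain $e^{\pm2i\nu t}$ and tend to zero by the Riemann–Lebesgue lemma. Since $\sum_\gamma\langle\pi^\nu(\gamma)u,u\rangle=\|\Sigma_{\rho+i\nu}u\|_{\Gamma\backslash\Omega}^2$, we get
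$$\lim_{t\to\infty}\|\Phi_t\|^2=\int_{\mathbb R}|h|^2\varrho\,d\nu.\tag{12}$$
In particular, every summand of $\Phi_t$ is bounded and tends weakly to zero.

*Step 2: the principal components.* Truncate $F_{h_t}$ as in (R3). Periodization is bounded in $L^2$ on functions supported over a fixed compact subset of $X\cup\Omega$. Convergence in $\mathcal C(G)$ implies convergence of $\pi(\cdot)v$ in $\mathcal H_\pi^\infty$ for tempered $\pi$. So (7) holds for $F_{h_t}$ and almost every tempered $\pi$, and (11) computes this transform.

For $\Theta_{q,h}$, conjugate so that $g_q=1$. Let $B\subset NM$ be the closure of $\Gamma_qN$, and let $\phi^q$ be the average of $\phi\circ\pi(b)$ over $b\in\Gamma_q\backslash B$. The function $W_{q,h}$ is left $B$-invariant, so unfolding gives
$$(\hat\Theta_{q,h})_\pi(\phi,v)=v_q\iint W_{q,h}(a_rk)\,\phi^q(\pi(a_rk)v)\,e^{-2\rho r}\,dr\,dk.\tag{13}$$

Let $\pi=\pi_{\sigma',s}$ with $s=\rho+i\nu$, $\nu>0$. Let $T_s$ be the average of $\Sigma_s^q\pi_{\sigma',s}(b)$ over $\Gamma_q\backslash B$. For $\operatorname{Re}s>\rho$, the section $T_sv$ is constant in the chart $N$, with value a fixed multiple of $\int_Bv_s(bw)\,db$. Therefore $T_s\pi_{\sigma',s}(a_r)=e^{(2\rho-s)r}T_s$, and this identity continues to $s=\rho+i\nu$. Averaging (9) gives
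$$\phi^q(\pi(a_r)v)=e^{sr}c_q(\phi)(v(1))+e^{(2\rho-s)r}\phi(\psi_qT_sv).$$
We insert this in (13), using $\int\check h(-r)e^{\pm i\nu r}dr=2\pi h(\pm\nu)$ and the Schur relation
$$\int_K\langle\xi_q,z(k)\rangle\,c_q(\phi)(v(k))\,dk=\delta_{\sigma',\sigma}\,\frac{c_q(\phi)(\xi_q)\,\langle v,z\rangle}{\dim\sigma}.$$
Together with (11), this gives
$$(\hat\Phi_t)_\pi=e^{i\nu t}h(\nu)\,\alpha_\pi+e^{-i\nu t}h(-\nu)\,\beta_\pi,\qquad\alpha_\pi(\phi,v)=\delta_{\sigma',\sigma}\,\ell_\nu(\phi)\langle v,z\rangle,\tag{14}$$
where the form $\beta_\pi$ is independent of $h$ and $t$. The form $\alpha_\pi$ is Hilbert–Schmidt, and hence so is $\beta_\pi$ for almost every $\pi$.

*Step 3: the other components tend to zero.* The functions $\Phi_t$ have $K$-types in a fixed finite set. By Corollary 9 and weak convergence, their components in $L^2_0$ tend to zero in norm.

The functions $F_{h_t}^\Gamma$ have no discrete series component, by (7) and Lemma 10. By (13), the transform of $\Theta_{q,h_t}$ depends on $\phi$ only through the $N$-invariant functional $\phi^q$. By (R1), the discrete series components of $\Theta_{q,h_t}$ therefore lie in a finite-dimensional space independent of $t$. So they also tend to zero.

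*Step 4: averaging.* Average $\|(\hat\Phi_t)_\pi\|^2$ over $t\in[T,2T]$. By (14), as $T\to\infty$ the averages converge pointwise to
$$|h(\nu)|^2\|\alpha_\pi\|^2+|h(-\nu)|^2\|\beta_\pi\|^2.$$
This limit is $\mu$-integrable by Fatou's lemma and (12). Twice the limit dominates the averages. Dominated convergence and Step 3 now give
$$\int|h|^2\,d\mathfrak m=\int|h|^2\varrho\,d\nu\qquad(h\in PW_0).$$
Here $\mathfrak m$ is the measure on $\mathbb R\setminus\{0\}$ that equals $\|\ell_\nu\|^2d\mu(\pi^\nu)$ on $(0,\infty)$. On $(-\infty,0)$ it is the image of $\|\beta_\pi\|^2d\mu$ under $\pi_{\sigma',\rho+i\nu}\mapsto-\nu$.

Polarize this identity with the pair $h_t,h$. It follows that the finite measures $|h|^2\mathfrak m$ and $|h|^2\varrho\,d\nu$ have the same Fourier transform, so they are equal. For each $\nu\neq0$ some $h\in PW_0$ has $h(\nu)\ne0$. Thus $\mathfrak m=\varrho\,d\nu$. ∎

## 7. Proofs of the theorems

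**The singular part of $\mu$.** Fix $\sigma$, and split the restriction of $\mu$ to $\{\pi^\nu:\nu>0\}$ into its absolutely continuous and singular parts with respect to $d\nu$. Apply Proposition 11 to a countable dense set of data $(u,\xi)$. For almost every $\nu$ with respect to the singular part, every $\phi\in\mathcal M_\nu$ has $\phi|_\Omega=0$ and $c_q(\phi)=0$ for all $q$.

Proposition 7(b) then gives $\phi\circ(1-L_s)=0$, where $s=\rho+i\nu$. So $\mathcal M_\nu=0$ unless $s\in\mathcal D_\sigma$, and in that case $\mathcal M_\nu$ is finite-dimensional by Proposition 4.

Let $L^2_d$ be the sum of these singular parts, the space $L^2_0$, and the discrete series part. Together with Lemma 8 and Corollary 9, this proves Theorem B(b). The first assertion of B(c) is Lemma 8(b).

**Proof of B(a).** On the absolutely continuous part, rescale the norms of the spaces $\mathcal M_\nu$ so that $\mu=d\nu$, allowing $\mathcal M_\nu=0$. For almost every $\nu$, Proposition 11 gives $\|\ell_\nu\|^2=\varrho(\nu)$ for a countable dense set of data. By continuity this holds for all data. Replacing $u$ by $\omega_\sigma(\nu)u$ and $\xi_q$ by $\omega_q\xi_q$, we see that
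$$I_\nu:(\Sigma_su,\xi)\longmapsto\Big(\phi\mapsto\phi(u)+\sum_qc_q(\phi)(\xi_q)\Big)$$
is a well-defined isometry from a subspace of $\mathcal B_{\sigma,\nu}$ into $\mathcal M_\nu^*$. The subspace is dense, because $\langle\Sigma_su,U\rangle_{\Gamma\backslash\Omega}=\langle u,U\rangle$. Extend $I_\nu$ to all of $\mathcal B_{\sigma,\nu}$.

By the Riesz representation theorem, each $\phi\in\mathcal M_\nu$ now satisfies the hypothesis of Proposition 7(b). That proposition says $\phi((1-L_s)f)=(I_\nu\mathbf A_sf)(\phi)$. For $s\notin\mathcal D_\sigma$, formula (6) turns this into
$$\phi(f)=(I_\nu\mathbf E_sf)(\phi)\qquad(f\in\mathcal E_\sigma,\ \phi\in\mathcal M_\nu).$$
In particular, no nonzero $\phi$ is annihilated by the range of $I_\nu$. Hence $I_\nu$ is unitary. By (7),
$$\widehat{F^\Gamma}_{\pi^\nu}(\,\cdot\,,v)=I_\nu\,\mathbf E_s\,\pi^\nu(F)v .$$
The unitary map of (R4) therefore becomes the map in B(a). This proves B(a).

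**No poles on the unitary axis.** Suppose that $\mathbf E_s$ has a pole at $s_0=\rho+i\nu_0$ with $\nu_0>0$. Choose $F\in C_c^\infty(G)$ and $v$ so that the leading Laurent coefficient does not annihilate $\pi_{s_0}(F)v$. Then
$$\|\mathbf E_s\pi_s(F)v\|_{\mathcal B_{\sigma,\nu}}\gtrsim|\nu-\nu_0|^{-1}$$
near $\nu_0$. This contradicts the square integrability in B(a). The case $\nu_0<0$ follows by complex conjugation, which replaces $\sigma$ by $\bar\sigma$. This completes the proof of Theorem A.

**Multiplicity of the discrete series.** Assume that $\Omega\ne\emptyset$ and that $\Gamma$ acts faithfully on $X$. Let $\pi$ be a discrete series representation with formal degree $d_\pi$, and let $v$ be a $K$-finite unit vector. The function $\mathbf e(g)=d_\pi\langle v,\pi(g)v\rangle$ is a nonzero projection in $C_r^*(G)$. It has rank one in $\pi$ and is zero in every other irreducible tempered representation. Choose a bi-$K$-finite $\beta\in C_c^\infty(G)$ with $\|\beta-\mathbf e\|_{C_r^*}<\frac13$, and write $R$ for the right regular representation.

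Suppose that $\pi$ has finite multiplicity. On $L^2_0$, the operator $R(\beta)$ has finite rank by Corollary 9. The orthogonal complement of $L_0^2$ is tempered, and there $R(\beta)$ is within $\frac13$ of the finite rank operator $R(\mathbf e)$. So the essential norm of $R(\beta)$ on $L^2(\Gamma\backslash G)$ is at most $\frac13$.

On the other hand, some $F\in C_c^\infty(G)$ with $\|F\|_2=1$ satisfies $\|R(\beta)F\|_2>\frac23$. Choose $x\in\Omega$ with trivial stabilizer, and $g_n\in G$ with $g_no\to x$. A neighbourhood of $x$ in $X\cup\Omega$ injects into the quotient. Hence, for large $n$, the functions $F(g_n^{-1}\cdot)^\Gamma$ are unit vectors whose images under $R(\beta)$ have norm greater than $\frac23$. They tend weakly to zero, which contradicts the bound on the essential norm. This completes the proof of Theorem B. ∎
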